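# HULLS OF SINGULAR CURVES IN COMPACT COMPLEX MANIFOLDS

Claude

*Autonomous unpublished manuscript*

**Abstract.** Harvey, Lawson and Wermer proved that the projective hull of a stable real analytic curve $\gamma\subset\mathbf P^n$ is, off $\gamma$, a one-dimensional subvariety. We show that real analyticity may fail on an arbitrary compact set $E\subset\gamma$, at the cost of removing the hull of $E$. Nothing need be removed if $E$ has logarithmic capacity zero. Moreover, $\mathbf P^n$ may be replaced by any compact complex manifold, Kähler or not. When $E$ is empty we prove, in the same generality, that stability is automatic, and we compute the hull. Finally, every Denjoy–Carleman class given by a sequence with $(M_j/j!)^{1/j}\to\infty$ contains a stable curve whose hull is non-trivial and contains no analytic disk.

## §1. Introduction.

By a theorem of Wermer [17], the polynomial hull of a compact real analytic curve in $\mathbf C^n$ is obtained by attaching a complex curve. Stolzenberg [16] extended this to the union of a smooth curve and a polynomially convex set.

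Harvey and Lawson [9] introduced a corresponding hull in compact manifolds. Let $X$ be a compact connected complex manifold of dimension $\ge2$, and let $\omega$ be a hermitian form on $X$, which we do not assume to be closed. Put $dd^c=\frac i\pi\partial\bar\partial$. For a compact set $K\subset X$ define
$$\Lambda_K(x)=\sup\{u(x): u\in C^\infty(X),\ dd^cu\ge-\omega,\ u\le0\text{ on }K\}.\tag{1.1}$$
By regularization [3], the supremum is unchanged if all $\omega$-plurisubharmonic functions are admitted. The sets $\widehat K(\Lambda)=\{\Lambda_K\le\Lambda\}$, $\Lambda\geq0$, are compact, and their union is the **hull** $\widehat K$. We call $K$ **stable** if $\widehat K=\widehat K(\Lambda)$ for some $\Lambda$. Neither notion depends on $\omega$. On $\mathbf P^n$ with the Fubini–Study form, $e^{\Lambda_K(x)}$ is the least constant $C$ such that
$$\|P(x)\|\le C^d\sup_K\|P\|\qquad\text{for all }P\in H^0(\mathbf P^n,\mathcal O(d)),\ d\ge1,$$
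so $\widehat K$ is the **projective hull** [9, §4].

By a **complex curve in** an open set $U$ we mean a closed analytic subset of $U$ of pure dimension one, possibly empty. The main theorem of Harvey, Lawson and Wermer [11] says that if $\gamma\subset\mathbf P^n$ is a stable finite union of closed real analytic curves, then $\widehat\gamma-\gamma$ is a complex curve in $\mathbf P^n-\gamma$. Their proof follows Bishop in constructing polynomials which are extremely small on all of $\gamma$. It therefore uses both the projective embedding and analyticity at every point. We remove both requirements.

Call $K$ **curvilinear at** $y$ if $K\cap U$ lies in a complex curve in $U$ for some neighborhood $U$ of $y$. By complexification, this holds wherever $K$ is locally a finite union of real analytic arcs. Let $\mathcal H^2$ denote two-dimensional Hausdorff measure.

**Theorem 1.1.** *Let $E\subset K\subset X$ be compact sets, with $K$ curvilinear at each point of $K-E$. Then for every $\Lambda$, the set $\widehat K(\Lambda)$ has locally finite $\mathcal H^2$-measure in $X-\widehat E(\Lambda)$.*

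**Theorem 1.2.** *Suppose in addition that $K$ is stable, with $\widehat K=\widehat K(\Lambda)$. Then $\widehat K-(K\cup\widehat E(\Lambda))$ is a complex curve in $X-(K\cup\widehat E(\Lambda))$. If $E$ has logarithmic capacity zero, then $\widehat K-K$ is a complex curve in $X-K$.*

Stability cannot be omitted here, even if $E$ is one point, and the capacity condition is sharp (Note 4.1). When $E$ is empty, stability is automatic.

**Theorem 1.3.** *In any compact complex manifold $X$, a compact set $K$ which is everywhere curvilinear is stable, and $\widehat K-K$ is a complex curve of finite area in $X-K$.*

Thus the statement conjectured for $\mathbf P^n$ in [11] holds with no algebraic or Kähler hypothesis. Section 5 gives formulas for $\widehat K$ and $\Lambda_K$.

It was suggested in [10, §2] that quasi-analyticity or pluripolarity might replace real analyticity. This fails even for stable curves.

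**Theorem 1.4.** *Let $M_0,M_1,\dots$ be positive numbers with $(M_j/j!)^{1/j}\to\infty$. There is a smooth function $f$ on the unit circle, with $|d^jf/d\theta^j|\le M_j$ for all $j$, whose graph $\gamma\subset\mathbf C^2\subset\mathbf P^2$ is stable and pluripolar, and whose hull $\widehat\gamma\neq\gamma$ contains no analytic disk.*

Our substitute for Bishop's argument is a local inequality of Kato type for positive currents, proved in §2. Roughly, a diffusion which respects the complex structure can split mass but cannot merge it. The closest earlier results on the Lelong numbers of such currents are those of Dinh and Lawrence [5], and those of Dinh, Nguyen and Nguyen [6] for pluriharmonic currents on compact Kähler manifolds.

All positive currents below have bidimension $(1,1)$. We use three known theorems, in which $\Omega$ is a complex manifold and $A\subset\Omega$ is a proper analytic subset.

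**(A)** (Dinh–Sibony [7, Thm. 1.3], extending [1].) *Let $R$ be a positive current on $\Omega$, with $dd^cR\le\mu$ on $\Omega-A$ for some positive measure $\mu$ on $\Omega$. Then the measure $dd^cR|_{\Omega-A}$ has locally finite mass near $A$, and its extension by zero is $\ge dd^c(1_{\Omega-A}R)$.*

**(B)** (Dinh–Lawrence [5].) *If $R\ge0$, $dd^cR\le0$, and $\operatorname{supp}R$ has locally finite $\mathcal H^2$-measure, then $\operatorname{supp}R$ is a complex curve in $\Omega$.*

**(C)** (Bishop [2].) *The closure in $\Omega$ of a complex curve of finite area in $\Omega-A$ is a complex curve in $\Omega$.*

## §2. The Truncation Theorem.

Let $T$ be a positive current on a complex manifold $\Omega$. In coordinates $y$ we write $T^{j\bar k}=T\wedge\frac i2dy_j\wedge d\bar y_k$ and $\|T\|=\sum T^{j\bar j}$, so that
$$T(dd^c\psi)=\frac2\pi\sum\int\psi_{j\bar k}\,dT^{j\bar k}.$$

**Definition 2.1.** A positive measure $\sigma$ is a **source** for $T$ if $dd^cT\ge-\sigma$ and, locally uniformly in $y$, $\sigma(B(y,r))\le Cr^2$.

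Throughout this section $T$ has a source $\sigma$, possibly zero. The Lelong–Jensen formula [15] then shows that $\|T\|(B(y,r))/\pi r^2+C'r^2$ increases with $r$, for a suitable constant $C'$. Hence the Lelong number
$$\nu(y)=\lim_{r\to0}\frac{\|T\|(B(y,r))}{\pi r^2}$$
exists, and is upper semicontinuous and locally bounded. Put $Z=\{\nu>0\}$.

**Lemma 2.1.** *The set $Z$ is countably 2-rectifiable, almost all of its tangent planes are complex lines, and $1_ZT=\nu[Z]$. If $A$ is a complex curve, then $1_AT=\nu[A]$.*

**Proof.** By Preiss [14], a measure whose 2-density exists and is positive and finite almost everywhere is rectifiable. Together with the density theorems [13, Ch. 6], this shows that $Z$ is rectifiable and $1_Z\|T\|=\nu\mathcal H^2|_Z$. The density theorems also show that $\|T\|$ vanishes on subsets of $\Omega-Z$ of finite $\mathcal H^2$-measure.

At almost every point of $Z$, the blow-ups of $(T^{j\bar k})$ converge to $b\,\mathcal H^2|_\Pi$. Here $\Pi$ is the tangent plane and $b\ge0$ is a non-zero constant matrix. The rescaled sources tend to zero, so $dd^c$ of this limit is a positive measure on $\Pi$. Let $\ell$ be a real linear form vanishing on $\Pi$. Testing on $\psi\ell^2$ gives $\sum b^{j\bar k}\ell_j\ell_{\bar k}=0$. So the range of $b$, which is a complex subspace, lies in $\Pi$, and therefore equals $\Pi$. The assertions follow. ∎

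In particular, $\nu$ is independent of coordinates up to $\mathcal H^2$-null sets. For a positive function $c$ we define the **truncation**
$$T_c=(\nu-c)^+[Z].$$
If $c$ is constant, then in each chart $\operatorname{supp}T_c$ lies in the closed set $\{\nu\ge c\}$. So for any hermitian metric $\omega$,
$$\mathcal H^2(\operatorname{supp}T_c)\le T(\omega)/c.\tag{2.1}$$

**Theorem 2.1.** *If $c>0$ is pluriharmonic, then $dd^cT_c\ge-\sigma$.*

We first identify $\nu$ with the atoms of the slices of $T$. Lebesgue measure on $\mathbf C$ is written $d^2\zeta$.

**Lemma 2.2.** *Let $\Omega\subset\mathbf C^n$ and $dd^cT=-\sigma$, and let $D'\Subset\Omega$ be a ball. For almost every linear form $z$, the measure $m=T\wedge\frac i2dz\wedge d\bar z$ has the same null sets as $\|T\|$, and on $D'$
$$m=\int m^\zeta\,d^2\zeta .$$
Here, for almost every $\zeta$, $m^\zeta$ is a finite measure on $D'\cap\{z=\zeta\}$, and $m^\zeta(\{y\})=\nu(y)$ at all points of that set.*

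**Proof.** The assertion about null sets follows from Fubini's theorem.

Let $\chi$ be a cutoff function and let $\varphi$ be smooth on $\mathbf C$. Expanding $T(dd^c(\chi\cdot\varphi\circ z))$ gives
$$\Big|\int\Delta\varphi\;dz_*(\chi m)\Big|\le C\|\varphi\|_{C^1}.$$
Thus $\Delta z_*(\chi m)$ is a compactly supported distribution of order one. Since $\log|\zeta|$ and its gradient are locally integrable, $z_*(\chi m)$ is absolutely continuous. Disintegration now gives the measures $m^\zeta$. By Lemma 2.1 and the area formula, $1_Zm^\zeta=\sum_{z(y)=\zeta}\nu(y)\delta_y$ for almost every $\zeta$.

It remains to exclude atoms outside $Z$. For $p\in D'$ put
$$\Phi_{z,s}(y)=\tfrac12\log(|z(y-p)|^2+s^2),\qquad \theta_z(p)=\lim_{r\to0}\,\liminf_{s\to0}\int_{B(p,r)}T\wedge dd^c\Phi_{z,s}.$$
The measure being integrated is $k_s(z-z(p))\,m$, where $k_s(\zeta)=s^2/\pi(|\zeta|^2+s^2)^2$ is an approximate identity. For almost every $\zeta$ we have $k_s(z-\zeta)m\to m^\zeta$ weakly. For such $\zeta$, $m^\zeta(\{p\})\le\theta_z(p)$ whenever $z(p)=\zeta$.

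The average of $\Phi_{z,s}$ over all unit forms $z$ is $\phi_s(|y-p|^2)$, where $0\le\phi_s'(t)\le1/2t$ and $|\phi_s''(t)|\le1/2t^2$. Put $\Psi=\phi_s(|y-p|^2)-\phi_s(r^2)$. Let $\chi$ be a standard cutoff for $B(p,r)$ in $B(p,2r)$. Then
$$T(dd^c(\chi\Psi))=-\int\chi\Psi\,d\sigma\le\int\log^+\frac r{|y-p|}\,d\sigma\le Cr^2 .$$
The terms of $dd^c(\chi\Psi)$ containing a derivative of $\chi$ are $O(r^{-2})$, uniformly in $s$. Hence
$$T(\chi\,dd^c\Psi)\le Cr^{-2}\|T\|(B(p,2r))+Cr^2 .$$
By Fatou's lemma, the average of $\theta_z(p)$ over $z$ is at most $C\nu(p)$. So for almost every $z$, the function $\theta_z$ vanishes $\|T\|$-almost everywhere off $Z$. For these $z$, almost no slice has an atom off $Z$. ∎

**Proof of Theorem 2.1.** The statement is local, and we begin with three reductions.

First, write $c=\operatorname{Re}f$ with $f$ holomorphic, and push $T$ forward by $y\mapsto(f(y),y)$. We may thus assume that $\Omega\subset\mathbf C^n$ with $n\ge2$, and that $c=\operatorname{Re}z$ for a linear form $z$.

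Second, add to the matrix $(T^{j\bar k})$ the identity matrix times a suitable positive multiple of the Newtonian potential of $dd^cT+\sigma$, restricted to a ball. This makes $dd^cT=-\sigma$ on the ball. The added current is absolutely continuous, so it does not charge rectifiable sets. By Lemma 2.1, $T_c$ is unchanged.

Third, $T_c$ depends continuously on $c$, so we may perturb $z$ and assume that Lemma 2.2 holds for it.

Complete $z$ to linear coordinates $y=(z,w)$. Take balls $D\Subset D'$ with $\operatorname{diam}D\le1$ and $\operatorname{Re}z>0$ on $\overline{D'}$. Write $T^{j\bar k}=a^{j\bar k}m$, and set
$$\mathcal L=\sum a^{j\bar k}\partial_j\bar\partial_k,\qquad\lambda=\min(1,c/\nu)\,m|_{D'}.$$
The atoms of almost every slice $\lambda^\zeta$ have mass at most $\operatorname{Re}\zeta$. We must show that $dd^c(T-T_c)\le0$, that is,
$$\int\mathcal L\psi\,d\lambda\le0\qquad\text{for }0\le\psi\in C_0^\infty(D).\tag{2.2}$$

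*Step 1: a diffusion.* Let $\kappa_\epsilon$ be the product of radial mollifiers in $z$ and in $w$. Put
$$T_\epsilon=T*\kappa_\epsilon+\epsilon I,\qquad m_\epsilon=T_\epsilon^{1\bar1},\qquad a_\epsilon=T_\epsilon/m_\epsilon,\qquad\lambda_\epsilon=\lambda*\kappa_\epsilon\le m_\epsilon .$$
Let $\mathcal L_\epsilon$ be the operator with coefficients $a_\epsilon$. Near $\overline D$ take the Cholesky factorization $a_\epsilon=bb^*$. The first row of $b$ is $(1,0,\dots,0)$. Extend $b$ to a smooth Lipschitz matrix on $\mathbf C^n$ with the same first row.

Let $Y_t^y$ be the stochastic flow of
$$dY=b(Y)\,d\beta,\qquad Y_0^y=y,$$
where $\beta$ is Brownian motion in $\mathbf C^n$ with $\mathbf E|\beta^j_t|^2=t$. Its generator in $D$ is $\mathcal L_\epsilon$, and
$$z(Y_t^y)=z(y)+\beta_t^1\qquad\text{for every }y.$$
Let $\tau^y$ be the exit time from $D$, and put $P_t\psi(y)=\mathbf E[\psi(Y_t^y);\,t<\tau^y]$.

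For $0\le\psi\in C_0^\infty(D)$, the function $u=P_t\psi\ge0$ solves $\partial_tu=\mathcal L_\epsilon u$ and vanishes on $\partial D$. Since $\sum\partial_j\bar\partial_kT_\epsilon^{j\bar k}\le0$, Green's formula gives $\frac d{dt}\int_Du\,m_\epsilon\le0$. Therefore
$$\lambda_{\epsilon,t}:=P_t^*(1_D\lambda_\epsilon)\le m_\epsilon.\tag{2.3}$$

The process $Y^y-Y^{y'}$ is a complex linear stochastic integral with respect to $\beta$, and $\log(|\cdot|^2+s^2)$ is plurisubharmonic. Apply Itô's formula and let $s\to0$. We find that $\log|Y^y-Y^{y'}|$, evaluated at time $\min(t,\tau^y,\tau^{y'})$, has expectation at least $\log|y-y'|$. This random variable is $\le0$. So for $y,y'\in D$ with $|y-y'|\ge r$, and $0<r,\delta<1$,
$$\Pr\{t<\min(\tau^y,\tau^{y'}),\ |Y_t^y-Y_t^{y'}|\le\delta\}\le\frac{\log r}{\log\delta}.\tag{2.4}$$
This bound is independent of $\epsilon$. (Logarithmic estimates for pairs of trajectories play a similar role for rough real flows in [4].)

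*Step 2: atoms do not grow.* Fix $t>0$, and let $\lambda_t$ be a weak limit in $D$ of $\lambda_{\epsilon,t}$ along a sequence $\epsilon\to0$. We claim that
$$\lambda_t\le\lambda.\tag{2.5}$$
By (2.3) we have $\lambda_t\le m$, and $m=\lambda$ outside $\{\nu>c\}$. By rectifiability, $\{\nu>c\}$ is covered, up to an $m$-null set, by countably many graphs $w=g(z)$ with $g$ continuous on $\mathbf C$. If $G\subset D\cap\{\nu>c\}$ is a compact subset of such a graph, then $\lambda(G)=\int_{z(G)}\operatorname{Re}\zeta\,d^2\zeta$. It suffices to bound $\lambda_t(G)$ by this integral.

Let $O\supset z(G)$ be a bounded open subset of the right half-plane, and put
$$N=\{z\in O,\ |w-g(z)|<\delta/2\}.$$
For $\zeta\in z(D)$ consider the random number
$$p(\zeta)=\lambda_\epsilon^\zeta\{y\in D:\ t<\tau^y,\ Y_t^y\in N\}.$$
Then $\lambda_{\epsilon,t}(N)=\int\mathbf E\,p(\zeta)\,d^2\zeta$. Any two points counted by $p(\zeta)$ have images with the same $z$-coordinate, so these images are within $\delta$ of each other.

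Let $q_\epsilon(\zeta)$ be the supremum of the $\lambda_\epsilon^\zeta$-masses of open balls of radius $r$. Separate the pairs of points according as $|y-y'|<r$ or $|y-y'|\geq r$. This gives $p^2\le pq_\epsilon+M$, where by (2.4)
$$\mathbf EM\le\lambda_\epsilon^\zeta(D)^2\,\frac{\log r}{\log\delta}.$$
It follows that $p\le q_\epsilon+\sqrt M$.

Moreover $p(\zeta)=0$ unless the path $\zeta+\beta^1$ stays in the right half-plane up to time $t$ and ends in $O$. Call this event $\mathcal E_\zeta$. The Dirichlet heat kernel of the half-plane is symmetric and preserves the function $\operatorname{Re}\zeta$. Hence
$$\int\Pr(\mathcal E_\zeta)\operatorname{Re}\zeta\,d^2\zeta=\int_O\operatorname{Re}\zeta\,d^2\zeta .$$

Define $q$ from $\lambda$ as $q_\epsilon$ was defined from $\lambda_\epsilon$. Then $q_\epsilon$ is at most the mollification of $q$, and mollification preserves $\operatorname{Re}\zeta$. Integrate the inequality
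$$p\le1_{\mathcal E_\zeta}\operatorname{Re}\zeta+(q_\epsilon-\operatorname{Re}\zeta)^++\sqrt M$$
and apply Jensen's inequality to the last two terms. We obtain
$$\lambda_{\epsilon,t}(N)\le\int_O\operatorname{Re}\zeta\,d^2\zeta+\int_{z(D')}(q-\operatorname{Re}\zeta)^+\,d^2\zeta+\lambda(D')\sqrt{\frac{\log r}{\log\delta}} .$$
Since $N$ is open and contains $G$, the same bound holds for $\lambda_t(G)$.

Let $\delta\to0$, and then let $r\to0$. The function $q(\zeta)$ decreases to the largest atom of $\lambda^\zeta$, so the middle term tends to zero by dominated convergence. Shrinking $O$ to $z(G)$ proves (2.5).

*Step 3: differentiation at $t=0$.* Fix $\psi$ as in (2.2), and fix $\eta>0$. Choose $\varphi\in C_0^\infty(D)$ with $\int|\mathcal L\psi-\varphi|\,dm<\eta$. The density $(\mathcal L_\epsilon\psi-\varphi)m_\epsilon$ differs from $((\mathcal L\psi-\varphi)m)*\kappa_\epsilon$ by $O(\epsilon)$ in $L^1$. So $\int|\mathcal L_\epsilon\psi-\varphi|\,m_\epsilon<\eta$ for small $\epsilon$.

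Dynkin's formula reads
$$\lambda_{\epsilon,t}(\psi)-\lambda_\epsilon(\psi)=\int_0^t\lambda_{\epsilon,s}(\mathcal L_\epsilon\psi)\,ds .$$
Applied to $\varphi$, together with (2.3), it gives $|\lambda_{\epsilon,s}(\varphi)-\lambda_\epsilon(\varphi)|\le C_\varphi s$, with $C_\varphi$ independent of $\epsilon$. Now apply it to $\psi$, use (2.3) again, and let $\epsilon\to0$. By (2.5),
$$0\ge\lambda_t(\psi)-\lambda(\psi)\ge t\lambda(\varphi)-t\eta-C_\varphi t^2 .$$
Dividing by $t$ and letting $t\to0$ gives $\lambda(\varphi)\le\eta$. Hence $\lambda(\mathcal L\psi)\le2\eta$, and (2.2) follows. ∎

**Corollary 2.1.** *Let $A$ be a complex curve in $\Omega$, and let $c>0$ be constant. Then*
$$dd^c(\nu[A])\ge1_A\,dd^cT,\tag{2.6}$$
$$dd^c\big((\nu-c)^+[A]\big)\le dd^cT_c+\sigma.\tag{2.7}$$

**Proof.** Inequality (2.6) follows from (A) and Lemma 2.1.

For (2.7) we work locally. By Fubini's theorem, a generic linear combination $f$ of defining functions of $A$ satisfies $\|T\|(\{f=0\}-A)=0$. We may assume $|f|<1$. The function $c_\epsilon=c-\epsilon\log|f|$ is positive and pluriharmonic where $f\ne0$. Since $\nu$ is locally bounded, $T_{c_\epsilon}$ vanishes near $\{f=0\}$. So $dd^cT_{c_\epsilon}\ge-\sigma$ everywhere, by Theorem 2.1. As $\epsilon\to0$, the current $T_{c_\epsilon}$ increases to $T_c-(\nu-c)^+[A]$. ∎

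## §3. The Finiteness Theorem.

This section proves Theorem 1.1. For a point mass on a Kähler manifold, the next lemma is due to Harvey and Lawson [9, §§11, 18], who build on Duval and Sibony [8]. We repeat their argument to show that $\omega$ need not be closed. The total mass of a positive measure is written $\|\cdot\|$.

**Lemma 3.1.** *Let $K\subset X$ be compact, and let $\sigma$ be a finite positive measure on $\widehat K(\Lambda)$. There are a positive current $T$ and a positive measure $\mu$ on $K$ such that*
$$dd^cT=\mu-\sigma,\qquad T(\omega)\le\Lambda\|\sigma\|.$$
*If $K$ is stable, one may take $\operatorname{supp}T\subset\widehat K$.*

**Proof.** Assume $\|\sigma\|=1$. Put $Y=\widehat K$ if $K$ is stable, and $Y=X$ otherwise. Consider the distributions $\mu-dd^cT$, where $\mu$ is a probability measure on $K$, and $T\ge0$ is supported in $Y$ with $T(\omega)\le\Lambda$. They form a compact convex set.

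If $\sigma$ is not in this set, the Hahn–Banach theorem gives a smooth function $v$ with
$$\int v\,d\sigma>\max_Kv+\Lambda b .$$
Here $b\ge0$ is the least number such that $dd^cv\ge-b\omega$ at all points of $Y$. Increase $b$ slightly and normalize $v$. Then $\max_Kv=0$, $\int v\,d\sigma>\Lambda$, and $dd^cv\ge-\omega$ on an open set $U\supset Y$. If $Y=X$, this contradicts (1.1).

Otherwise $Y=\widehat K=\widehat K(\Lambda_0)$ for some $\Lambda_0$. Put $C=1+\max|v|$. Since $\Lambda_K=\infty$ on the compact set $X-U$, some maximum $u$ of finitely many competitors in (1.1) exceeds $\Lambda_0+2C$ there. The function $\max(v,\,u-\Lambda_0-C)$ is then $\omega$-plurisubharmonic on $X$ and equals $v$ on $\widehat K$. This is again a contradiction. ∎

**Proof of Theorem 1.1.** Let $x_0\notin\widehat E(\Lambda)$. Choose $\eta>0$ and a smooth $\omega$-plurisubharmonic function $u$ with $u<0$ on $E$ and $u(x_0)>\Lambda+\eta$. It suffices to show that the compact set
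$$Q=\widehat K(\Lambda)\cap\{u\ge\Lambda+\eta\}$$
has finite $\mathcal H^2$-measure.

Let $\delta>0$, and let $\sigma$ be a positive measure on $Q$ with $\sigma(S)\le(\operatorname{diam}S)^2$ whenever $\operatorname{diam}S<\delta$. If $\mathcal H^2(Q)=\infty$, Frostman's lemma [13, Ch. 8] provides such measures with $\|\sigma\|\to\infty$ as $\delta\to0$. So it is enough to bound $\|\sigma\|$ independently of $\delta$. Note that $\sigma\le\frac4\pi\mathcal H^2$.

Take $T$ and $\mu$ from Lemma 3.1. Then $\sigma$ is a source for $T$. Fix a constant $c>0$. Below, $C$ denotes constants independent of $\delta$, $\sigma$ and $c$.

By Theorem 2.1, $dd^cT_c$ is a measure whose negative part is at most the restriction of $\sigma$ to $\operatorname{supp}T_c$. Its integral is zero because $X$ is compact. So (2.1) gives
$$\|(dd^cT_c)^+\|=\|(dd^cT_c)^-\|\le\sigma(\operatorname{supp}T_c)\le\frac{C\|\sigma\|}c.\tag{3.1}$$

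Next, $\int u\,d\mu=\int u\,d\sigma+T(dd^cu)\ge\eta\|\sigma\|$. The compact set $K'=K\cap\{u\ge0\}$ therefore satisfies
$$\|\sigma\|\le C\mu(K').\tag{3.2}$$

This set misses $E$. We can thus cover it by finitely many sets $\{\psi=1\}$, chosen independently of $\sigma$, where $\psi\in C_0^\infty(U)$, $0\le\psi\le1$, and $K\cap U$ lies in a complex curve $A$ in $U$. For each of them $\int_A\psi\,d\sigma\le C$. By (2.6),
$$\int\psi\,d\mu\le\int_A\nu\,dd^c\psi+C\le\int_A(\nu-c)^+\,dd^c\psi+C(1+c).$$
By (2.7), $dd^c((\nu-c)^+[A])$ is a measure on $A$ which is at most $1_A(dd^cT_c+\sigma)$. So the last integral is at most $\|(dd^cT_c)^+\|+C$.

Summing over the cover and using (3.1) and (3.2), we find
$$\|\sigma\|\le\frac Cc\|\sigma\|+C(1+c).$$
The choice $c=2C$ gives the required bound. ∎

## §4. The Analyticity Theorem.

A compact set $E\subset X$ has **logarithmic capacity zero** if
$$\iint\log\operatorname{dist}(y,e)\,d\mu(y)\,d\mu(e)=-\infty$$
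for every probability measure $\mu$ on $E$. Countable compact sets and sufficiently thin Cantor sets are examples.

**Proof of Theorem 1.2.** We may assume $\widehat K\neq K$. Let $\sigma$ be a probability measure whose atoms form a countable dense subset of $\widehat K-K$ and carry all its mass. Lemma 3.1 gives a positive current $T$, supported in $\widehat K$, with $dd^cT=-\sigma$ on $X-K$. In particular $\operatorname{supp}T-K=\widehat K-K$. By Theorem 1.1 this set has locally finite $\mathcal H^2$-measure outside $\widehat E(\Lambda)$. The first assertion now follows from (B).

For the second assertion, it suffices to show that $\widehat E=E$ when $E$ has capacity zero. Suppose $x\in\widehat E-E$. Apply Lemma 3.1 to $E$ and $\delta_x$. This gives a probability measure $\mu$ on $E$ such that
$$\int u\,d\mu\ge u(x)-\Lambda_E(x)$$
for all $\omega$-plurisubharmonic $u$. Cutting off $\log|y-e|$ in the charts of a finite atlas, we obtain $\alpha>0$ and $\omega$-plurisubharmonic functions
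$$u_e=\alpha\log\operatorname{dist}(\cdot,e)+O(1),$$
uniformly in $e\in E$. The numbers $u_e(x)$ are bounded below. Hence $\mu$ has finite logarithmic energy, a contradiction. ∎

**Note 4.1.** Lawson and Wermer [12] constructed a closed curve in $\mathbf P^2$, real analytic except at one point, for which $\widehat\gamma-\gamma$ is not closed in $\mathbf P^2-\gamma$. So stability is needed in Theorem 1.2.

The capacity condition is also sharp. Let $E\subset\mathbf R\times\{0\}\subset\mathbf C^2$ be *any* compact set of positive capacity. Let $J_k$ be its closed $1/k$-neighborhood in $\mathbf R$, and put
$$K=E\cup\bigcup_{k\ge1}J_k\times\{1/k\}.$$
Off $E$, this is a locally finite union of segments. Let $Y$ be the union of the projective lines $w=0$ and $w=1/k$, and let $\ell_0,\ell_1,\dots$ be unit linear forms defining them. Comparison with the Green function of $\mathbf C-E$ on each line shows that $\Lambda_K$ is bounded on $Y$. The $\omega$-plurisubharmonic function $\sum_k2^{-k-1}\log\|\ell_k\|$ equals $-\infty$ exactly on $Y$. So $K$ is stable and $\widehat K=Y$, which is not analytic along $w=0$.

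## §5. The Stability Theorem.

Let $\mathcal S$ be the set of all irreducible germs of complex curves in $X$, and let $\rho:\mathcal S\to X$ send a germ to its base point. The branches of a complex curve $A$ form its normalization $\widetilde A\subset\mathcal S$. With these normalizations as open subsets, $\mathcal S$ is a Hausdorff Riemann surface with uncountably many components. The map $\rho$ is holomorphic and has discrete fibres.

A compact set $L\subset\mathcal S$ meets each fibre in finitely many germs. Taking the union of these germs, we see:

**(5.1)** *Every point of $X$ has a neighborhood $U$ such that $L\cap\rho^{-1}(U)\subset\widetilde A$ for some complex curve $A$ in $U$.*

Let $K$ be compact and everywhere curvilinear. Write it as a finite union of compact sets $K_j$ lying in complex curves $A_j$, and put
$$\widetilde K=\bigcup_j\big(\widetilde A_j\cap\rho^{-1}(K_j)\big).$$
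This set is compact, and $\rho(\widetilde K)=K$.

**Definition 5.1.** A **hole** is a relatively compact component of $\mathcal S-\widetilde K$ whose boundary is not polar. Let $H$ be the union of the holes. Let $G$ be its Green function, normalized by $dd^cG(s,\cdot)=-\delta_s$, and put
$$V(s)=\int_HG(s,\cdot)\,\rho^*\omega .$$

**Theorem 5.1.** *The function $V$ is bounded, $\widehat K=K\cup\rho(H)$, and*
$$\Lambda_K(x)=\min\{V(s):s\in H,\ \rho(s)=x\}\qquad\text{for }x\in\widehat K-K .$$

In particular $K$ is stable. Theorem 1.3 then follows from Theorems 1.1 and 1.2 with $E=\emptyset$.

**Lemma 5.1.** *The set $\widetilde K\cup H$ is compact, $V$ is bounded, and $\Lambda_K\circ\rho\le V$ on $H$.*

**Proof.** All holes lie in the finitely many components $S$ of $\mathcal S$ which meet $\widetilde K$.

If $S$ is non-compact, it is classical that filling in the relatively compact complementary components of a compact set gives a compact set. Also, $dd^cv=-\rho^*\omega$ has a smooth solution on $S$.

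If $S$ is compact and contains a hole, then $\widetilde K\cap S$ is not polar, and $S\subset\widetilde K\cup H$. The set $\widetilde K\cap S$ carries a measure $\kappa$ of mass $\int_S\rho^*\omega$ with bounded potential. We solve $dd^cv=\kappa-\rho^*\omega$ on $S$.

In both cases $v$ is bounded on $H\cap S$, and $V\le v-\inf_{H\cap S}v$ there.

Finally, let $u$ be a competitor in (1.1). Then $u\circ\rho-V$ is subharmonic on each hole, with upper limit $\le0$ at the boundary. So $u\circ\rho\le V$. ∎

**Lemma 5.2.** *Let $x\notin K$, and let $T\ge0$ satisfy $dd^cT=\mu-\delta_x$, where $\mu$ is a probability measure on $K$. Then there is a point $s\in H$ with $\rho(s)=x$ and $V(s)\le T(\omega)$.*

**Proof.** We apply §2 on $X-\{x\}$, with source zero and constant $c>0$, and extend $T_c$ by zero across $x$.

Testing the equation on $|y-x|^2\chi((y-x)/r)$, with $\chi$ a cutoff and $r\to0$, shows that $T$ has no mass at $x$. By Theorem 2.1, $dd^c(T-T_c)\le\mu$ away from $x$. By (A) this holds on all of $X$. Therefore
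$$dd^cT_c=\mu_c-\delta_x,\qquad\text{where }\mu_c\text{ is a probability measure.}\tag{5.2}$$

Put $\mathcal S'=\mathcal S-\rho^{-1}(x)$. By (2.6), the locally bounded function $\nu\circ\rho$ agrees almost everywhere on $\mathcal S'$ with a subharmonic function $g\ge0$. (The singular germs form a discrete set, which is removable.) Put $g_c=(g-c)^+$. From (2.6), (2.7) and (5.1) we get
$$\rho_*(1_{\widetilde K}\,dd^cg)\ge\mu,\qquad\rho_*(1_L\,dd^cg_c)\le\mu_c\quad\text{for every compact }L\subset\mathcal S'.\tag{5.3}$$
Letting $c\to0$, we see that $dd^cg$ has mass at most 1 on every compact set. It has mass at least 1 on $\widetilde K$. Hence $g$ is harmonic on $\mathcal S'-\widetilde K$. On each component of this set, either $g>0$ or $g\equiv0$.

Choose $\psi\in C_0^\infty(\mathcal S')$ with $0\le\psi\le1$ and $\psi=1$ near $\widetilde K$. Put $L=\operatorname{supp}\psi$. By compactness we can fix $c>0$ so that, near each point of $\operatorname{supp}d\psi$, either $g>c$ or $g\equiv0$. Then $g-g_c$ is locally constant near $\operatorname{supp}d\psi$, and Stokes' theorem gives
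$$\int\psi\,dd^cg_c=\int\psi\,dd^cg=1 .$$
This exhausts the mass allowed by (5.2) and (5.3). So $\mu_c$ is carried by $\rho(L)$, and $g_c$ is harmonic on $\mathcal S'-L$.

The compact set $Y=\operatorname{supp}T_c$ has finite $\mathcal H^2$-measure by (2.1). By (B), $Y-\rho(L)$ is a complex curve in $X-\rho(L)$. By (5.1) and (C), $Y$ is curvilinear at the points of $\rho(L)$ as well. Form a compact set $\widetilde Y\subset\mathcal S$ in the same way as $\widetilde K$. Outside $\widetilde Y$, the set $\rho^{-1}(Y)$ is discrete. Hence $g_c$ vanishes outside $\widetilde Y$.

Near $x$, the current $T_c$ is integration over the branches of $Y$ with the non-negative harmonic weight $g_c$. By Bôcher's theorem and (5.2), $g_c$ has logarithmic poles at finitely many points $s_i\in\rho^{-1}(x)$, with coefficients $\alpha_i>0$ satisfying $\sum\alpha_i=1$. The function $g$ has the same poles. Across $\rho^{-1}(x)$, the functions $g$ and $g_c$ extend superharmonically to $\mathcal S-\widetilde K$ and $\mathcal S-L$ respectively.

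Let $W$ be the component of $\mathcal S-\widetilde K$ containing $s_i$. Then $g>0$ on $W$. A component of $W-L$ either equals $W$, or has a boundary point in $W\cap\partial L\subset\operatorname{supp}d\psi$. In both cases $g_c$ is positive somewhere on that component, and hence everywhere on it. Thus $W\subset L\cup\widetilde Y$, so $W$ is relatively compact.

If $\partial W$ were polar, $W$ would be a compact surface minus a polar set. It could then carry no non-constant positive superharmonic function, whereas $g$ is one. So $W$ is a hole.

The Riesz decomposition now gives $g\ge\sum\alpha_iG(s_i,\cdot)$ on $H$. By Lemma 2.1, and by (5.1) applied to $\overline H$,
$$T(\omega)\ge\int_Hg\,\rho^*\omega\ge\sum\alpha_iV(s_i).$$
One of the points $s_i$ therefore has the required property. ∎

**Proof of Theorem 5.1.** For $x\in\widehat K-K$, Lemma 3.1 gives a current as in Lemma 5.2 with $T(\omega)\le\Lambda_K(x)$. Now combine Lemmas 5.1 and 5.2. ∎

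## §6. Regularity of the Curve.

This section proves Theorem 1.4. Analytic disks are excluded by a dense set of branch points, as in Wermer's example [18]. The additional task is to insert these branch points while keeping the best constant bounded.

Let $\omega$ be the Fubini–Study form on $\mathbf P^2$, and let $o$ be the point at infinity on the $w$-axis.

**Definition 6.1.** A **model** is a pair $(\Sigma,f)$ of the following kind. The set $\Sigma=\{P=0\}$ is a non-singular algebraic curve in $\mathbf P^2-\{o\}$. The function $f$ is holomorphic near the unit circle, and satisfies $P(z,f(z))=0$ and $P_w(z,f(z))\ne0$ there.

Let $\gamma_f$ be the graph of $f$ over the circle. Let $V$ be the continuous function on $\Sigma$ with $V=0$ on $\gamma_f$ and $dd^cV=-\omega$ elsewhere. Put $\Lambda(\Sigma,f)=\max V$. By the maximum principle, every $\omega$-plurisubharmonic $u$ satisfies
$$u\le\max_{\gamma_f}u+\Lambda(\Sigma,f)\qquad\text{on }\Sigma.\tag{6.1}$$

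**Lemma 6.1.** *Fix a model $(\Sigma,f)$, an open disk $O\subset\mathbf C$, and $\delta>0$. There are a circle $\ell\subset O$ and models $(\Sigma_\epsilon,f_\epsilon)$, defined for small $\epsilon>0$, with these properties:*

1. *As $\epsilon\to0$, $\Sigma_\epsilon\to\Sigma$ in the Hausdorff metric, and $f_\epsilon\to f$ uniformly on a fixed neighborhood of the unit circle.*
2. *$\Sigma_\epsilon$ contains no continuous graph over $\ell$.*
3. *$\Lambda(\Sigma_\epsilon,f_\epsilon)<\Lambda(\Sigma,f)+\delta$.*

**Proof.** Let $d=\deg P$. Choose a regular value $a\in O$ of $z|_\Sigma$ with $|a|\ne0,1$. Choose $r>1$ so close to 1 that the annulus $\mathcal A=\{1/r\le|z|\le r\}$ omits $a$ and lies in the domain of $f$.

The restriction of $\frac12\log(1+|z|^2+|f|^2)$ to the unit circle is real analytic. After decreasing $r$, this restriction extends harmonically to a neighborhood of $\mathcal A$. Subtracting the extension gives a potential $v(z)$ for $\omega$ on the graph of $f$, with $v=0$ on $|z|=1$.

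Fix a small $\eta>0$ and consider the equation
$$t^k=(z-a)(t-Rz^{kd-1}),\qquad e^{-3\eta}<R<e^{-2\eta}.\tag{6.2}$$
For large $k$ the following hold, uniformly in $R$.

(i) For $1/r\le|z|\le1$, exactly one root $t=\tau(z)$ lies in $|t|\le e^{-\eta}$. It is simple and lies in the interior of this disk. Also $|\tau|\ge e^{-4\eta}$ on $|z|=1$.

(ii) For $|z|=1$, all roots satisfy $|t|\le e^\eta$.

(iii) For $|z|=r$, all roots satisfy $|t|\ge re^{-\eta}$.

Statement (i) follows from Rouché's theorem. Statement (ii) follows from $|t|^k\le C(1+|t|)$, and (iii) from $Rr^{kd-1}\le|t|+C|t|^k$. Fix such a $k\ge3$.

Regard $t$ as the fibre coordinate of $\mathcal O(d)\to\mathbf P^2$. Let $\Sigma_\epsilon$ be the compact curve in the total space defined by (6.2) and $P=\epsilon t$.

For all but finitely many $R$, these equations are transversal along $\Sigma_0$. Indeed, over $z=0$ and $z=\infty$ the roots $t$ are simple. Over $z=a$, the function $z$ is a coordinate on $\Sigma$, and the $z$-derivative of (6.2) is non-zero. Elsewhere $\Sigma_0$ is the level set, at level $R$, of a regular function on a smooth surface. Fix such an $R$.

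For small $\epsilon$ the curves $\Sigma_\epsilon$ then form a smooth family. For $\epsilon\ne0$, the substitution $t=P/\epsilon$ identifies $\Sigma_\epsilon$ with a non-singular plane curve omitting $o$. In particular all members of the family are connected. Define $f_\epsilon$ by $P(z,f_\epsilon(z))=\epsilon\tau(z)$, using the implicit function theorem. Since $\tau$ is a simple root, $(\Sigma_\epsilon,f_\epsilon)$ is a model, and property 1 holds.

Around a small circle $\ell$ centered at $a$, the roots of (6.2) are permuted cyclically. So the part of $\Sigma_0$ over $\ell$ is a covering with no section. This persists for small $\epsilon$, which gives property 2.

It remains to prove property 3. Let $\phi:\Sigma_0\to\Sigma$ be the projection, and let $\Gamma\subset\Sigma_0$ be the lift of $\gamma_f$ given by $t=\tau$. Let $V_0$ vanish on $\Gamma$ and satisfy $dd^cV_0=-\phi^*\omega$ elsewhere. Solutions of the Dirichlet problem vary continuously in smooth families, so $\Lambda(\Sigma_\epsilon,f_\epsilon)\to\max V_0$. Put $M=\max_{\phi^{-1}(\gamma_f)}V_0$. The maximum principle gives
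$$V_0\le V\circ\phi+M .$$
It therefore suffices to make $M<\delta$.

Take the part of $\Sigma_0$ lying over the graph of $f|_{\mathcal A}$, and delete the points with $t=\tau(z)$, $|z|<1$. In the interior of the remaining region, $V_0+v$ is harmonic. It vanishes on $\Gamma$ and is at most $M+C_0$, where $C_0=\max V+\max_{\mathcal A}|v|$.

The function $h=2\log|t|-\log|z|+8\eta$ is harmonic on this region. By (i) and (iii), $h\ge0$ on $\Gamma$ and $h\ge\log r$ on the rest of the boundary. Hence $V_0+v\le(M+C_0)h/\log r$. By (ii), $h\le10\eta$ over $|z|=1$. Therefore
$$M\le\frac{10\eta}{\log r}\,(M+C_0).$$
Since $r$ and $C_0$ do not depend on $\eta$, we have $M<\delta$ if $\eta$ was chosen small enough. ∎

**Proof of Theorem 1.4.** Let $O_1,O_2,\dots$ be disks forming a base for the topology of $\mathbf C$. Start with $\Sigma_1=\{w=0\}$ and $f_1=0$. We choose models $(\Sigma_n,f_n)$, and decreasing compact neighborhoods $N_n$ of $\Sigma_n$ omitting $o$, so that:

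(a) $|d^j(f_{n+1}-f_n)/d\theta^j|\le2^{-n}M_j$ on the circle for all $j$, and $\Lambda(\Sigma_{n+1},f_{n+1})\le\Lambda(\Sigma_n,f_n)+2^{-n}$;

(b) $N_{n+1}$ contains no continuous graph over a certain circle $\ell_n\subset O_n$;

(c) $N_n$ lies within $1/n$ of $\Sigma_n$, and meets each line through $o$ in a set of area less than $1/n$;

(d) if $\Sigma_n=\{P_n=0\}$ and $u_n=\log\|P_n\|/\deg P_n$, then
$$\sup_{N_{n+1}}u_n+n\le\inf_{\mathbf P^2-N_n}u_n .$$

At each stage we apply Lemma 6.1 with $\epsilon$ small, and then take $N_{n+1}$ thin. The derivative bounds in (a) follow from Cauchy's estimates, because $\inf_jM_js^j/j!>0$ for every $s>0$. Condition (b) can be met because a graph over $\ell_n$ close enough to $\Sigma_{n+1}$ selects a continuous sheet. Condition (c) can be met because each line through $o$ meets $\Sigma_n$ in a finite set. Condition (d) can be met because $u_n=-\infty$ exactly on $\Sigma_n$.

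Let $f=\lim f_n$, let $\gamma$ be its graph, and put $Y=\bigcap N_n$. Then $\gamma\subset Y$, and $f$ satisfies the required bounds.

Passing to the limit in (6.1) for smooth $u$ shows that $\Lambda_\gamma\le\Lambda(\Sigma_1,f_1)+1$ on $Y$. By (d), $\Lambda_\gamma\ge n$ outside $N_n$. So $\widehat\gamma=Y$ and $\gamma$ is stable.

The set $Y$ meets every line through $o$, so $Y\ne\gamma$. Since $Y\ne\mathbf P^2$, the curve $\gamma$ is pluripolar [9, Cor. 4.4]. By (c), an analytic disk in $Y$ cannot lie in a line through $o$. It would therefore contain a holomorphic graph over some $O_n$, contrary to (b). ∎
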